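\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,float}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\head}{\operatorname{head}}
\newcommand{\defi}{\operatorname{def}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cS}{\mathcal S}

\title{Minimum-Cost Rooted $k$-Vertex-Connectivity in $\tilde O(km+k^4n)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a digraph with $n$ vertices and $m$ arcs, we find a cheapest subgraph that has $k$ internally vertex-disjoint paths from a root to every other vertex in $\tilde O(km+k^4n)$ expected time. The algorithm is Las Vegas and strongly polynomial. Frank and Tardos (1989) showed that this problem is solvable in polynomial time, and the best previous bound known to us is $O(k^2n^2m)$ (Gabow, 1993).

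We build on the batching of shortest augmenting paths that Zhou (2026) introduced for arc-disjoint paths. That algorithm relies on a decomposition of the current solution into forests, which does not capture vertex cuts. We replace the forests by a Helly theorem for tight sets and by local flow computations in a random order.

As a consequence, minimum-cost $2$- and $3$-vertex-connected spanning subgraphs of an undirected graph can be approximated within a factor of $2$ in near-linear time.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A network that distributes data from one source should keep working when some of its relay stations fail. By Menger's theorem, every surviving vertex stays reachable after any $k-1$ failures if it is joined to the source by $k$ paths with no common inner vertex.

This leads to \emph{minimum-cost rooted $k$-vertex-connectivity}, also called the $k$-outconnected subgraph problem. We treat it with vertex capacities. The input is a directed multigraph $G=(V,E)$ with $n\ge2$ vertices and $m$ arcs, a root $r$, an integer $k\ge1$, real arc costs $c$, and capacities $g:V-r\to\{1,\dots,k\}$. A set $F\subseteq E$ is \emph{rooted $(k,g)$-connected} if, for every $v\ne r$, it contains $k$ arc-disjoint paths from $r$ to $v$ such that each $u\notin\{r,v\}$ lies on at most $g(u)$ of them. We want such a set of minimum cost. The choice $g\equiv1$ asks for internally vertex-disjoint paths, and $g\equiv k$ for arc-disjoint paths.

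For $k=1$ this is the minimum-cost arborescence problem, which takes $O(m+n\log n)$ time~\cite{GGST}. For $g\equiv k$ it is minimum-cost $k$-arborescence packing, which Zhou~\cite{Zhou} recently solved in $\tilde O(km+k^4n)$ time.\footnote{The notation $\tilde O$ suppresses powers of $\log(kn)$.}

The known algorithms for vertex-disjoint paths are much slower. Frank and Tardos~\cite{FT} gave the first polynomial one, by a reduction to submodular flows, and Gabow~\cite{Gab93} obtained the bound $O(k^2n^2m)$. Frank~\cite{Frank} later introduced the capacities $g$ and reduced the problem to weighted matroid intersection. We know of no subquadratic algorithm, even for $k=2$. In contrast, randomized algorithms can \emph{test} $k$-vertex-connectivity of a digraph in $\tilde O(k^2m)$ time~\cite{FNSYY}. The gap matters because the rooted problem is a standard subroutine in approximation algorithms for vertex-connected network design~\cite{KR,ADNP,KN,CV}.

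We show that the optimization problem also takes near-linear time whenever $k$ is polylogarithmic.

\begin{theorem}\label{thm:main}
There is a Las Vegas algorithm that finds a minimum-cost rooted $(k,g)$-connected arc set, or reports that there is none, in expected time
\begin{equation}\label{eq:time}
O\bigl(km\log^2(kn)+k^4n\log^4(kn)\bigr).
\end{equation}
It only adds, subtracts and compares costs. For constant $k$ the bound is $O(m\log^2n+n\log^4n)$.
\end{theorem}

A feasible instance has $m\ge k(n-1)$, so~\eqref{eq:time} is $\tilde O(k^3m)$. Up to logarithms, this improves Gabow's bound by a factor of at least $n^2/k$. Unlike the algorithms of Gabow and Zhou, ours is randomized.

The outer loop is Zhou's: every tight block that still lacks an arc proposes one shortest augmenting path, and a maximal compatible family of proposals is executed at once. The difficulty lies in carrying out one round. In~\cite{Zhou}, the blocks, the paths and the compatible family all come from a decomposition into $k$ forests. Our contribution is to compute all three for vertex cuts, where forests no longer describe the tight sets.

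\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Paths & Running time & Reference\\
\midrule
$k=1$ & $O(m+n\log n)$ & \cite{GGST}\\
arc-disjoint & $\tilde O(km+k^4n)$ & \cite{Zhou}\\
\midrule
vertex-disjoint & polynomial & \cite{FT}\\
vertex-disjoint & $O(k^2n^2m)$ & \cite{Gab93}\\
any capacities & polynomial & \cite{Frank}\\
any capacities & $\tilde O(km+k^4n)$ expected & \textbf{Theorem~\ref{thm:main}}\\
\bottomrule
\end{tabular}
\caption{Exact algorithms for minimum-cost rooted $k$-connectivity with real costs.}
\end{table}

\paragraph{Applications.}
We combine Theorem~\ref{thm:main} with the reductions of Khuller and Raghavachari~\cite{KR} and of Auletta, Dinitz, Nutov and Parente~\cite{ADNP}. For undirected graphs this gives near-linear-time $2$-approximations for the $2$- and $3$-vertex-connected spanning subgraph problems. Within the time bound~\eqref{eq:time}, it also gives ratio $2$ for the undirected rooted problem and ratio $2+2(k-1)/n$ for $k$-vertex-connectivity with metric costs (Corollary~\ref{cor:apps}).

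\paragraph{Organization.}
Section~\ref{sec:overview} explains the ideas, and Section~\ref{sec:prelim} sets up the matroid. Section~\ref{sec:batch} adapts the batching framework. Sections~\ref{sec:local} and~\ref{sec:compress} contain the new subroutines and the proof of Theorem~\ref{thm:main}. The applications are in Section~\ref{sec:apps}.

\section{Overview}\label{sec:overview}

Split each vertex $v\neq r$ into a \emph{body} $v$, which receives arcs, and a \emph{port} $v^+$, which sends them. Join the body to the port by $g(v)$ parallel arcs. Given a partial solution $I$, add virtual arcs from the root until every body has indegree $k$. Then $I$ is independent in Frank's matroid exactly when every body can receive $k$ units of flow. A set of nodes is \emph{tight} if exactly $k$ arcs enter it. The maximal tight sets with a body are the \emph{blocks}. The fundamental circuit of an arc is read from the smallest tight set containing both its ends.

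\paragraph{Zhou's batching (Section~\ref{sec:batch}).}
A shortest augmenting path remains in one block until its last arc, so paths from different blocks are disjoint. After one update of the vertex prices, all these paths have adjusted cost zero. Any subfamily that preserves independence therefore preserves optimality. A maximal subfamily supplies at least a $1/(k+1)$ fraction of the missing arcs. These arguments are from~\cite{Zhou}. They survive here because blocks have disjoint sets of bodies, although they may share ports.

\paragraph{Why forests do not suffice.}
For arc-disjoint paths, every tight set is a subtree of each of the $k$ forests. Now take $g\equiv1$, and let $k$ vertices send arcs to each of many vertices $a_1,\dots,a_s$. Their $k$ ports, together with \emph{any} subset of the $a_i$, form a tight set. No tree on the vertices has all these subsets as subtrees. Nor can we turn to $k$ arborescences with vertex-disjoint root paths, since these need not exist for $k\ge3$~\cite{Huck}.

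\paragraph{Local flows in a random order (Section~\ref{sec:local}).}
We order the bodies at random and compute a flow to each body, with the earlier bodies acting as sources. Earlier vertices play this role in classical connectivity algorithms~\cite{Even,HO}, and randomized local flow searches appear in~\cite{FNSYY}. The searches for the $i$th body meet $O(kn/i)$ bodies in expectation, so the total work is a harmonic sum. This is enough to choose a maximal compatible family.

Finding the blocks takes one more idea. The local flow to $v$ either reveals the $k$ arcs entering the block of $v$, or it meets an earlier body of that block. So $v$ needs to be tested against only $2k$ known blocks. One test may be long. However, it identifies every member of the block that it visits, and it visits nonmembers in an order that does not depend on the random choices. We pay for the members by amortization and for the nonmembers by sampling.

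\paragraph{A Helly theorem and balanced pivots (Section~\ref{sec:compress}).}
A single residual graph describes all tight sets through a given body. We would like to choose a body that lies in all large tight sets, and recurse on the tight sets that avoid it. Centroids are used in a related way by Gabow~\cite{Gab95} for set families, and by De\'ak and Madarasi~\cite{DM} within a forest decomposition. In the example above there is no such body, but the $k$ ports together can serve as the sink of a flow.

We prove that this is the only exception. Tight sets with pairwise tight intersections have a tight common intersection, which either contains a body or consists of ports of total capacity $k$. In both cases we obtain a balanced recursion. It produces a digraph with $O(kn\log n)$ arcs that encodes all fundamental circuits by reachability. One run of Dijkstra's algorithm then finds all proposals.

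\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Matroid Terminology}

Loops and arcs into $r$ are never needed for connectivity, so we ignore them. We assume $c\ge0$: arcs of negative cost can be given cost zero and added to the output. Arithmetic on costs and drawing a random index take constant time. Logarithms are binary and are taken to be at least $1$. Let $V_0=V-r$.

Let $I$ be independent in a matroid. An element $e\notin I$ is \emph{free} if $I+e$ is independent. For a nonfree $e\notin I$, let $C(e)$ be the set of $f\in I$ for which $I-f+e$ is independent.

\begin{lemma}[Matroid facts]\label{lem:matroid}
Let $I$ be independent.
\begin{enumerate}[label=(\alph*)]
\item $I$ minimizes a cost function $a$ over all independent sets if and only if: $a(f)\le0$ for all $f\in I$; $a(e)\ge0$ for all free $e$; and $a(e)\ge a(f)$ for all nonfree $e\notin I$ and $f\in C(e)$.
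\item Let $e_1,\dots,e_q\notin I$ be distinct and nonfree. Let $f_i\in C(e_i)$, and suppose $f_j\notin C(e_i)$ whenever $i<j$. Then $I-\{f_1,\dots,f_q\}+\{e_1,\dots,e_q\}$ is independent and has the same closure as $I$.
\end{enumerate}
\end{lemma}
Part (a) is the usual optimality criterion; a proof is in~\cite[Lemma~5.1]{Zhou}. Independence in (b) is a case of the unique-matching lemma~\cite[Theorem~39.13]{Sch}. The closures agree because the new set has size $|I|$ and is spanned by $I$.

\subsection{The Split Network and Tight Blocks}

Each $v\in V_0$ gives two \emph{nodes}, the body $v$ and the port $v^+$. The port has \emph{capacity} $g(v)$. Let $N$ be the set of all nodes. A \emph{node set} is a subset $X\subseteq N$, so it never contains $r$. We write $\|X\|$ for its number of bodies. An arc $(u,v)\in E$ lies \emph{inside} $X$ if $u\ne r$ and $u^+,v\in X$. For $I\subseteq E$, let $I[X]$ be the arcs of $I$ inside $X$, and put
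\[
b(X)=k\|X\|+\sum_{v^+\in X,\ v\notin X}g(v),\qquad \rho_I(X)=b(X)-|I[X]|.
\]

Call $I$ \emph{bounded} if every vertex has indegree at most $k$ in $I$. The \emph{deficiency} $\defi_I(v)$ of $v\in V_0$ is then $k$ minus its indegree. The \emph{split network} $D_I$ on $N+r$ has
\begin{itemize}
\item $g(v)$ parallel arcs $v\to v^+$ for each $v\in V_0$;
\item an arc $u^+\to v$ for each $(u,v)\in I$, where $r^+$ means $r$;
\item $\defi_I(v)$ parallel \emph{virtual} arcs $r\to v$ for each $v\in V_0$.
\end{itemize}
Every body has indegree $k$ in $D_I$, and $\rho_I(X)$ is the number of arcs of $D_I$ entering $X$. In particular $b=\rho_\varnothing$ is submodular. Since $|I[X]|$ is supermodular in $X$, the function $\rho_I$ is submodular for every $I\subseteq E$.

A set $I\subseteq E$ is \emph{independent} if $\rho_I(X)\ge k$ for every node set $X$ with a body. For independent $I$, call a node set $X$ \emph{heavy} if $\rho_I(X)\ge k$, and \emph{tight} if $\rho_I(X)=k$. We allow tight sets without bodies.

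\begin{lemma}[Uncrossing]\label{lem:uncross}
If $X$ and $Y$ are tight and $X\cap Y$ is heavy, then $X\cap Y$ and $X\cup Y$ are tight. A tight set without bodies has no tight proper subset.
\end{lemma}
\begin{proof}
Every set with a body is heavy. On sets of ports, $\rho_I$ is the sum of the capacities. This proves the second claim and shows that supersets of heavy sets are heavy. Thus $X\cap Y$ and $X\cup Y$ both have value at least $k$, and by submodularity their values sum to at most $2k$.
\end{proof}

A \emph{block of a node set $U$} is a maximal tight subset of $U$ that contains a body. A single body is tight. So by Lemma~\ref{lem:uncross}, each body $v\in U$ lies in exactly one block of $U$, and this block contains every tight subset of $U$ through $v$. The blocks of $N$ are simply called the \emph{blocks} of $I$.

\begin{lemma}[Free arcs and circuits]\label{lem:circuit}
Let $I$ be independent and $e\notin I$. Then $I+e$ is dependent if and only if $e$ lies inside the block of $\head(e)$. In that case there is a smallest tight set $X_e$ with $e$ inside, and $C(e)=I[X_e]$.
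\end{lemma}
\begin{proof}
Adding $e$ lowers $\rho_I$ by one on the sets with $e$ inside, and changes no other value. So the sets violated by $I+e$ are the tight sets with $e$ inside. They all contain $\head(e)$, so they are closed under union and intersection. Removing $f$ repairs all of them exactly when $f$ lies inside the smallest one.
\end{proof}

\begin{lemma}[Matroid formulation; Frank~\cite{Frank}]\label{lem:frank}
The independent sets form a matroid. A set with indegree $k$ at every $v\in V_0$ is rooted $(k,g)$-connected if and only if it is independent. Every minimal rooted $(k,g)$-connected set has these indegrees.
\end{lemma}
\begin{proof}
The empty set and all subsets of independent sets are independent. Let $I$ be a maximal independent subset of some $S\subseteq E$, with blocks $T_1,\dots,T_q$. The sets $S[T_i]$ are disjoint, and they cover $S\setminus I$ by Lemma~\ref{lem:circuit}. Any independent $J\subseteq S$ has $|J[T_i]|\le b(T_i)-k=|I[T_i]|$. Hence $|J|\le|I|$, and we have a matroid.

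By Menger's theorem, $F$ is rooted $(k,g)$-connected if and only if, in its split network without virtual arcs, at least $k$ arcs enter every node set with a body. This gives the second claim. For the third, suppose $v$ has indegree above $k$ in such a set. Fix $k$ arc-disjoint paths to $v$ in the split network, and delete an unused arc into $v$. Each set entered by the deleted arc contains $v$, so the $k$ paths still enter it. Thus $F$ was not minimal.
\end{proof}

\subsection{Algorithmic Tools}\label{sec:tools}

Flows in a split network are integral, with at most one unit on each arc. The \emph{residual graph} is obtained by reversing the arcs that carry flow. A node set is \emph{closed} if no residual arc enters it. Suppose that a flow has value $\lambda$, that $X$ contains all its sinks, and that $X$ contains no source that emits flow. Then exactly $\rho_I(X)-\lambda$ residual arcs enter $X$. Hence, as in~\cite{PQ},
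\begin{equation}\label{eq:closed}
X\text{ is closed}\iff\rho_I(X)=\lambda .
\end{equation}

A \emph{backward search} follows residual arcs against their direction and stops at the first source it meets. We store the arcs $v\to v^+$ as one arc with a multiplicity, and each port lists its outgoing arcs that carry flow. Suppose all searches made for one flow reach $s$ bodies in total, counting the sink. Then each of them takes $O(ks)$ time, since every arc it examines enters one of these bodies or a port that feeds one.

\begin{lemma}[Random prefixes]\label{lem:random}
Let $v_1,\dots,v_\nu$ be a uniformly random ordering of $\nu$ bodies. Fix $i$, condition on $v_i=v$, and let $R=\{v_1,\dots,v_{i-1}\}$.
\begin{enumerate}[label=(\alph*)]
\item Suppose a deterministic procedure learns about the ordering only by asking whether bodies are in $R$, and finds at most $j$ distinct members of $R$. Then it asks about $O((j+1)\nu/i)$ distinct bodies in expectation.
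\item Fix $M$ sequences, each made of distinct bodies other than $v$. The longest prefix of any of them that avoids $R$ has expected length $O((\nu/i)\log M)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let the procedure go on to ask about all remaining bodies other than $v$. Its answers to distinct questions form a uniformly random arrangement of $i-1$ positives and $\nu-i$ negatives. The positives cut the negatives into $i$ runs, each of expected length $(\nu-i)/i$. The original procedure sees at most $j+1$ runs.

(b) The case $i=1$ is trivial. For $i\ge2$, a given prefix of length $\ell$ avoids $R$ with probability at most $(1-\frac{i-1}{\nu-1})^\ell\le e^{-\ell i/(2\nu)}$. Now sum $\min\{1,Me^{-\ell i/(2\nu)}\}$ over $\ell\ge1$.
\end{proof}

\section{Batching Framework}\label{sec:batch}

This section transfers the price update, the batching rule and the progress bound of~\cite[Sections~4.2 and~5]{Zhou} to Frank's matroid. They are stated there for unions of forests, so we give proofs.

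First add $k+1$ \emph{artificial} arcs from $r$ to each $v\in V_0$, each of cost $1+c(E)$. The instance is now feasible. An optimal solution uses an artificial arc exactly when the original instance is infeasible. From now on $E$ includes these $O(kn)$ arcs; this does not affect~\eqref{eq:time}.

\subsection{Price Invariant}

For prices $h:V_0\to\mathbb R$, let $a_h(e)=c(e)-h(\head(e))$. We keep a bounded independent set $I$ and prices $h$ such that
\begin{equation}\label{eq:inv}
a_h(I)\le a_h(J)\qquad\text{for every independent }J.
\end{equation}
This holds at the start, with $I=\varnothing$ and $h=0$. On sets with all indegrees equal to $k$, the costs $a_h$ and $c$ differ by a constant. So once $|I|=k(n-1)$, the set $I$ is optimal by Lemma~\ref{lem:frank}.

The \emph{exchange graph} $\Gamma$ has vertex set $V_0+t$, where $t$ is a new sink. It has two kinds of edges:
\begin{itemize}
\item for each nonfree $e\notin I$ and each $f\in C(e)$, an edge $\head(e)\to\head(f)$ with length $c(e)-c(f)$ and label $(e,f)$;
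\item for each free $e$, an edge $\head(e)\to t$ with length $c(e)$ and label $e$.
\end{itemize}
Each $v\in V_0$ has an edge to $t$, because some artificial arc into $v$ is unused, and unused arcs leaving $r$ are free.

\begin{lemma}[Price update]\label{lem:price}
Under~\eqref{eq:inv}, $\Gamma$ has no negative cycle. If $d(v)$ is the distance from $v$ to $t$ in $\Gamma$, then~\eqref{eq:inv} also holds with $d$ in place of $h$.
\end{lemma}
\begin{proof}
Put $h(t)=0$. The last two conditions of Lemma~\ref{lem:matroid}(a) say exactly that $h(x)\le w+h(y)$ for each edge $x\to y$ of length $w$. Summing along cycles and paths shows that no cycle is negative and that $h\le d$. The distances $d$ satisfy the same edge inequalities. Finally, $a_d(f)\le a_h(f)\le0$ for $f\in I$.
\end{proof}

\subsection{Local Proposals}

A block $T$ is \emph{deficient} if it has a body of positive deficiency. Choose one such body $u_T$. The \emph{proposal} of $T$ is a shortest path from $u_T$ to $t$ in $\Gamma$ that has the fewest edges among all shortest paths. Write its labels as
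\[
(e_0,f_0),\ \dots,\ (e_{q-1},f_{q-1}),\ e_q .
\]
Its \emph{exchanges} replace $f_j$ by $e_j$ for all $j<q$, and its \emph{last arc} is $e_T=e_q$. The path is simple, so these arcs are distinct. Making the exchanges and adding $e_T$ raises the indegree of $u_T$ by one and changes no other indegree. For a set $\cS$ of deficient blocks, let $J_\cS$ result from $I$ by making the exchanges of all $T\in\cS$.

\begin{lemma}[Locality]\label{lem:locality}
All arcs exchanged by the proposal of $T$ lie inside $T$. The arc $e_T$ has its head in $T$ but is not inside $T$. Each $J_\cS$ is independent and has the same closure as $I$, and every block of $I$ is tight for $J_\cS$.
\end{lemma}
\begin{proof}
If $j<q$ and $\head(e_j)\in T$, then $X_{e_j}\subseteq T$. So $e_j$ and $f_j$ lie inside $T$, and $\head(e_{j+1})=\head(f_j)\in T$. Induction and Lemma~\ref{lem:circuit} give the first two claims.

Since the path is shortest, $a_d(e_j)=a_d(f_j)$ for all $j<q$. Suppose $f_j\in C(e_i)$ with $i,j<q$. Then $a_d(e_i)\ge a_d(f_j)=a_d(e_j)$ by Lemma~\ref{lem:price}. If equality held with $j>i$, the edge labeled $(e_i,f_j)$ would give a shortest path with fewer edges. Hence $(a_d(e_j),j)\le(a_d(e_i),i)$ lexicographically.

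Order the exchanges of each block by these pairs, and concatenate the lists. The circuits from different blocks are disjoint, so Lemma~\ref{lem:matroid}(b) applies. Finally, the number of arcs inside each block is unchanged.
\end{proof}

Let $A$ be the set of all last arcs. Call $A'\subseteq A$ \emph{compatible} if $I\cup A'$ is independent. By Lemma~\ref{lem:locality}, we may replace $I$ by any $J_\cS$ in this definition.

\begin{algorithm}[H]
\caption{One phase}\label{alg:phase}
\begin{algorithmic}[1]
\State compute the blocks of $I$
\State compute the distances $d$ and the proposal of every deficient block
\State let $J$ result from $I$ by making the exchanges of all proposals
\State extend $J$ to a basis $J\cup A'$ of $J\cup A$
\State $\cS\gets\{T:e_T\in A'\}$;\quad $I\gets J_\cS\cup A'$;\quad $h\gets d$
\end{algorithmic}
\end{algorithm}

\subsection{Optimality and Progress}

\begin{lemma}\label{lem:phase}
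A phase keeps $I$ bounded and independent and preserves~\eqref{eq:inv}. After $O(k\log(kn))$ phases, $|I|=k(n-1)$.
\end{lemma}
\begin{proof}
The set $A'$ is a maximal compatible set, so $I'=J_\cS\cup A'$ is independent. It is bounded because each $u_T$ had positive deficiency. Every proposal satisfies $a_d(e_j)=a_d(f_j)$ and $a_d(e_T)=0$. Thus $a_d(I')=a_d(I)$, and Lemma~\ref{lem:price} gives the invariant.

The old blocks are tight for $I'$. So a block $S$ of $I'$ contains each old block with which it shares a body. Suppose $S$ is deficient for $I'$ and contains no head of an arc of $A'$. Then $S$ shares no body with a member of $\cS$, and the arcs into its bodies have not changed. Hence $S$ is a deficient block of $I$. Its last arc $e_S$ is not inside $S$, so it is free for $I'$. This contradicts the maximality of $A'$.

So $I'$ has at most $|A'|$ deficient blocks. Each has total deficiency at most $k$, since its virtual arcs are among the $k$ arcs entering it. Let $\delta$ and $\delta'$ be the total deficiencies before and after the phase. Then $\delta'\le k|A'|=k(\delta-\delta')$, that is, $\delta'\le\frac{k}{k+1}\delta$. Initially $\delta=k(n-1)$.
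\end{proof}

It remains to implement lines 1, 2 and 4 in near-linear time.

\section{Local Flows in a Random Order}\label{sec:local}

\subsection{Finding a Maximal Compatible Set}

The set $J\cup A$ in Algorithm~\ref{alg:phase} is bounded, so the next lemma implements line~4.

\begin{lemma}[Basis extension]\label{lem:extend}
Given a bounded set $K$ and an independent set $J\subseteq K$, a basis of $K$ containing $J$ can be found in $O(k^3n\log n)$ expected time.
\end{lemma}
\begin{proof}
Order $V_0$ at random as $v_1,\dots,v_\nu$. Let $K_i$ be the arcs of $K$ with head in $\{v_i,\dots,v_\nu\}$. For $i=\nu,\dots,1$ we turn a basis $L$ of $K_{i+1}$ containing $J\cap K_{i+1}$ into a basis $L'$ of $K_i$ containing $J\cap K_i$. Write $v=v_i$ and $R=\{v_1,\dots,v_{i-1}\}$.

\emph{Localization.} Compute a maximum flow from $R+r$ to $v$ in the fixed network $D_K$, using at most $k+1$ backward searches. Let $X_0$ be the set reached by the final, unsuccessful search. It minimizes $\rho_K$ among node sets that contain $v$ and avoid $R$. For any such set $X$, submodularity gives $\rho_K(X\cap X_0)\le\rho_K(X)$. For $L'\subseteq K$ we have $\rho_{L'}(X)=\rho_K(X)+|(K\setminus L')[X]|$, and the last term is monotone in $X$. Therefore
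\begin{equation}\label{eq:localize}
\rho_{L'}(X\cap X_0)\le\rho_{L'}(X).
\end{equation}

\emph{Repair.} Let $L^+$ consist of $L$ and all arcs of $K$ into $v$, and start with $L'=L^+$. Let $\mu$ be the minimum of $\rho_{L'}(X)$ over $v\in X\subseteq X_0$, and let $X^*$ be the smallest minimizer. While $\mu<k$, delete from $L'$ an arc of $L'[X^*]\setminus J$, and update $\mu$ and $X^*$. Such an arc exists because $\rho_J(X^*)\ge k$. It lies inside every minimizer, so each deletion raises $\mu$ by exactly one.

We check that the final $L'$ is independent. Let $X$ contain a body. If $v\notin X$, then $L'[X]\subseteq L[X]$. If $X$ contains a body of $R$, then $k$ virtual arcs of $D_{L'}$ enter that body. Otherwise~\eqref{eq:localize} applies. In each case $\rho_{L'}(X)\ge k$.

If $\mu_0$ is the initial value of $\mu$, we made $k-\mu_0$ deletions. Every independent subset of $L^+$ omits at least that many arcs inside the initial $X^*$. So $L'$ is a basis of $L^+$, and hence of $K_i$. No arc of $J$ was deleted.

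\emph{Running time.} We obtain $\mu$ and $X^*$ from a maximum flow to $v$ in $D_{L'}$, where everything outside $X_0$ is a source. After a deletion, we cancel the flow path or cycle through the deleted arc, if there is one, and augment at most twice. So step $i$ makes $O(k)$ searches of cost $O(ks)$ each, where $s$ is the number of bodies reached during localization. Localization depends only on $v$ and on membership in $R$, and it finds at most $k$ members of $R$. By Lemma~\ref{lem:random}(a), $\mathbb E[s]=O(kn/i)$. Summing over $i$ gives the bound.
\end{proof}

\subsection{Computing Tight Blocks}\label{sec:blocks}

Fix a bounded independent set $I$, and write $D=D_I$ and $\rho=\rho_I$. Section~\ref{sec:compress} needs the blocks of several node sets that differ in one port, so we compute these together. Let $U$ be a node set with $\nu$ bodies. Let $Z$ be either a set of at most $k$ ports or the set $\{r\}$. We want the blocks of $U-z$ for every $z\in Z$. The choice $Z=\{r\}$ gives the blocks of $U$ itself.

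Write $B_z(v)$ for the block of $U-z$ containing the body $v$. The \emph{cut} $\partial B$ of a tight set $B$ is the set of $k$ arcs of $D$ entering it.

\begin{lemma}[A cut determines its block]\label{lem:cut}
A block $B$ of $U-z$ consists of exactly those nodes of $U-z$ that cannot be reached from outside $U-z$ in $D-\partial B$.
\end{lemma}
\begin{proof}
The unreachable nodes form a superset of $B$ that is entered only by arcs of $\partial B$. This superset is tight, so it equals $B$ by maximality.
\end{proof}

For each $z$ we will \emph{label} every body $v$ with the cut of $B_z(v)$. Cuts are kept as sorted lists in a search tree, and a label is a pointer to an entry. We go through the bodies in a random order $v_1,\dots,v_\nu$. When we reach $v=v_i$, all bodies of $R=\{v_1,\dots,v_{i-1}\}$ have their labels, and some other bodies may have labels too.

\begin{lemma}[Few candidates]\label{lem:candidates}
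In $O(k^3\nu/i)$ expected time we can find a set $H\subseteq R$ of at most $2k$ bodies, and an arc set $\partial_z$ for each $z\in Z$, such that $B_z(v)\cap H=\varnothing$ implies $\partial B_z(v)=\partial_z$.
\end{lemma}
\begin{proof}
The sources are the bodies of $R$ and everything outside $U$. Send $k$ units of flow to $v$ by $k$ backward searches. These succeed because $I$ is independent. By~\eqref{eq:closed}, the set $X=\{v\}$ is now closed.

We enlarge $X$ as follows. Take an arc of $D$ entering $X$ whose tail $y$ is not yet \emph{certified}, and search backward from $y$, skipping $X$. If the search meets a source, certify $y$. Otherwise add all reached nodes to $X$. Stop when all arcs entering $X$ have certified tails.

The set $X$ stays closed and contains no source, so it stays tight. A certified node has a residual path from a source, so it never joins $X$. It is therefore the tail of an arc entering the final $X$. Hence at most $k$ of these searches succeed. Let $H$ be the bodies of $R$ at which the at most $2k$ successful searches of both kinds ended.

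For $z\in Z$, let $X_z$ be the nodes of $X$ that have no residual path from $z$. This set is closed and avoids $z$. It contains $v$ because $\{v\}$ is closed. So $X_z$ is tight and $X_z\subseteq B_z(v)$. Put $\partial_z=\partial X_z$.

Suppose $B=B_z(v)$ avoids $H$. Then all the flow starts outside $B$, so $B$ is closed by~\eqref{eq:closed}. Consequently $B$ contains no certified node and no node of $X\setminus X_z$, as each of them has a residual path from outside $B$. Every arc entering $X_z$ has a tail of one of these two kinds. So all $k$ arcs of $\partial_z$ enter $B$, and $\partial B=\partial_z$.

Let $s$ be the number of bodies reached. The successful searches cost $O(k^2s)$. The unsuccessful ones cost $O(ks)$ in total, because they scan each node once. A residual path that ends in $X$ lies within $X$, so each $X_z$ is found in $O(ks)$ time from the subgraph induced by $X$. No labels were used, so Lemma~\ref{lem:random}(a) gives $\mathbb E[s]=O(k\nu/i)$.
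\end{proof}

\begin{lemma}[Membership test]\label{lem:member}
Let $B$ be a block of $U-z$ with known cut, and suppose $v$ has no label for $z$. We can decide whether $v\in B$ in $O(k(1+p+\ell))$ time. Here $p$ is the number of previously unlabeled bodies that the test labels, all of them correctly. The number $\ell$ is the length of the longest prefix avoiding $R$ of a sequence of distinct bodies other than $v$ that depends only on $v$, $z$ and $B$.
\end{lemma}
\begin{proof}
Run a depth-first search from $v$ in the reverse of $D-\partial B$, with a fixed order on every adjacency list. Skip bodies labeled $\partial B$. Abort on meeting a node outside $U-z$, the root, or a body with a different label. By Lemma~\ref{lem:cut}, the search aborts exactly when $v\notin B$.

If it does not abort, all visited nodes lie in $B$. If it aborts, mark the visited nodes from which the examined arcs lead to the place where it stopped. No arc of the searched graph leaves $B$, so the marked nodes are outside $B$. All nodes on the search stack are marked. Thus an unmarked visited node has had all its arcs examined, and they lead only to unmarked visited nodes and to bodies of $B$. By Lemma~\ref{lem:cut}, the unmarked visited nodes lie in $B$. In both cases we have identified all visited bodies of $B$, and we label them.

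When the search steps into $B$, it returns without visiting any node outside $B$. So, if $v\notin B$, it visits the nodes outside $B$ in the same order as the depth-first search from $v$ with $B$ deleted. Let the sequence list the bodies other than $v$ that this second search visits before leaving $U-z$. If $v\in B$, take the empty sequence. The sequence does not depend on the labels. Our search aborts no later than at its first member of $R$. Each visited body costs $O(k)$ time.
\end{proof}

\begin{lemma}[Computing blocks]\label{lem:blocks}
The blocks of $U-z$, for all $z\in Z$ together, can be computed in $O(|U|+k^3\nu\log^2(kn))$ expected time.
\end{lemma}
\begin{proof}
For $v=v_i$, apply Lemma~\ref{lem:candidates}. For each $z$ for which $v$ is unlabeled, test whether $v\in B_z(y)$ for the bodies $y\in H$, one at a time. A successful test labels $v$. If all tests fail, then $B_z(v)$ avoids $H$, and $\partial_z$ is the correct label.

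A body is labeled once for each $z$, so the terms $p$ cost $O(k^2\nu)$ in total. Step $i$ makes at most $2k^2$ tests. For fixed $v$ there are at most $k\nu$ pairs $(z,B)$. By Lemma~\ref{lem:random}(b), the largest $\ell$ over all these pairs has expectation $O((\nu/i)\log(kn))$. So the remaining cost of step $i$, including the search-tree operations, is $O(k^3(\nu/i)\log(kn))$ in expectation. Now sum over $i$.

The labels give the bodies of each block $B$. By Lemma~\ref{lem:cut}, a port $w^+\in U-z$ belongs to $B$ exactly when $w\in B$ or $w^+$ is the head of an arc of $\partial B$. Listing all blocks therefore takes $O(k^2\nu)$ more time.
\end{proof}

\section{Compressing the Exchange Graph}\label{sec:compress}

The graph $\Gamma$ has an edge for every pair $f\in C(e)$, which is too many to list. We now encode these pairs in a small graph. We keep $I$, $D$ and $\rho$ as in Section~\ref{sec:blocks}.

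\subsection{A Helly Theorem for Tight Sets}

\begin{theorem}[Helly property]\label{thm:helly}
If $X_1,\dots,X_s$ are tight and their pairwise intersections are heavy, then $X_1\cap\dots\cap X_s$ is tight.
\end{theorem}
\begin{proof}
For $s\le2$ this is Lemma~\ref{lem:uncross}. Let $s=3$. Write $\gamma(X,Y)$ for the number of arcs of $D$ between $X\setminus Y$ and $Y\setminus X$, in either direction. Counting arcs gives
\begin{equation}\label{eq:identity}
\rho(X)+\rho(Y)=\rho(X\cap Y)+\rho(X\cup Y)+\gamma(X,Y).
\end{equation}
For $X_1$ and $X_2$ all four values of $\rho$ equal $k$, so $\gamma(X_1,X_2)=0$.

Put $Y_1=X_1\cap X_3$ and $Y_2=X_2\cap X_3$. Both are tight by Lemma~\ref{lem:uncross}. So is $Y_1\cup Y_2=(X_1\cup X_2)\cap X_3$, which is the intersection of two tight sets and contains the heavy set $Y_1$. Since $Y_1\setminus Y_2\subseteq X_1\setminus X_2$ and $Y_2\setminus Y_1\subseteq X_2\setminus X_1$, we have $\gamma(Y_1,Y_2)=0$. Now~\eqref{eq:identity} gives $\rho(Y_1\cap Y_2)=k$, as required.

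For $s>3$, replace $X_{s-1}$ and $X_s$ by their intersection. By the case $s=3$, the new family satisfies the hypothesis, and we use induction.
\end{proof}

\subsection{Balanced Pivots}

Let $P$ be a tight set with $\nu\ge1$ bodies. The ports of $P$ whose bodies lie outside $P$ have total capacity at most $k$. So $|P|\le2\nu+k$, and $O(k\nu)$ arcs of $D$ have their head in $P$.

A \emph{pivot} is a set $Z\subseteq P$ that is either a single body or a set of ports of total capacity $k$. Consider the blocks of $P-z$ for all $z\in Z$. Call two of them adjacent if they share a body. The union of the blocks in one connected component is a \emph{branch} of $Z$. The branches are tight by Lemma~\ref{lem:uncross}, and no two share a body. Moreover,
\begin{equation}\label{eq:branch}
\text{every tight subset of $P$ with a body contains $Z$ or lies in a branch.}
\end{equation}

For $\frac12\le\theta<1$, let $Z_\theta$ be the intersection of all tight $X\subseteq P$ with $\|X\|>\theta\nu$. Any two such sets share a body, so $Z_\theta$ is tight by Theorem~\ref{thm:helly}. A body in $Z_{1/2}$ is clearly a pivot with small branches. The next lemma covers the case in which there is no such body.

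\begin{lemma}[Pivots made of ports]\label{lem:ports}
If $W=Z_{1/2}$ has no body, then $W$ is a pivot, and each of its branches has at most $\nu/2$ bodies.
\end{lemma}
\begin{proof}
The set $W$ is tight, so its ports have total capacity $k$. By Lemma~\ref{lem:uncross}, if two tight sets contain $W$ and share no body, then their intersection is exactly $W$.

Suppose a branch $Y$ has more than $\nu/2$ bodies. List the tight subsets of $P$ with more than $\nu/2$ bodies as $L_1=Y,L_2,L_3,\dots$. Let $j$ be the first index for which $L_1\cap\dots\cap L_j$ has no body. Put $S_0=L_1\cap\dots\cap L_{j-1}$ and $L=L_j$. These two sets are tight, contain $W$, and share no body. Each of them contains a body of $Y$.

By the definition of a branch, there is a sequence $B_1,\dots,B_q$ of blocks, each missing a port of $W$, in which consecutive blocks share a body, $B_1$ shares a body with $S_0$, and $B_q$ shares a body with $L$. All the sets $S_i=S_0\cup B_1\cup\dots\cup B_i$ are tight. Let $i\ge1$ be the first index for which $S_i$ shares a body with $L$.

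Then $S_{i-1}\cap L=W$, while $B_i$ shares a body with $S_{i-1}$ and a body with $L$. Theorem~\ref{thm:helly} shows that $S_{i-1}\cap L\cap B_i=W\cap B_i$ is tight. But this is a proper subset of $W$, contradicting Lemma~\ref{lem:uncross}.
\end{proof}

\begin{lemma}[Finding a pivot]\label{lem:pivot}
In $O(k^3\nu\log^2(kn))$ expected time we can find a pivot of $P$, together with its branches, such that every branch has at most $0.9\nu$ bodies.
\end{lemma}
\begin{proof}
For $y\in P$, let $\beta(y)$ be the largest value of $\|B\|/\nu$ over the blocks $B$ of $P-y$, or $0$ if there is no block. Then $y\in Z_\theta$ if and only if $\beta(y)\le\theta$.

Draw bodies $v,w$ of $P$ independently and uniformly. Let $\pi(y)$ be the probability that $y$ lies in the smallest tight set containing $v$ and $w$. This set avoids $y$ exactly when $v$ and $w$ lie in one block of $P-y$. Hence $1-\pi(y)=\sum_B(\|B\|/\nu)^2$, and
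\begin{equation}\label{eq:pi}
\beta(y)^2\le1-\pi(y)\le\beta(y).
\end{equation}
To compute this smallest set, send $k$ units from outside $P$ to $v$, and collect the nodes with a residual path to $v$ or $w$. This is correct by~\eqref{eq:closed} and takes $O(k^2\nu)$ time. By Hoeffding's inequality, $O(\log(kn))$ samples give estimates $\hat\pi$ that, with probability at least $1/2$, are all within $0.01$ of $\pi$. Assume for now that they are.

If some body $y$ has $\hat\pi(y)\ge0.24$, choose $Z=\{y\}$. By~\eqref{eq:pi}, $\beta(y)\le\sqrt{0.77}<0.9$.

Otherwise choose $Z=\{y:\hat\pi(y)\ge0.47\}$. In this case every body has $\pi<1/4$ and hence $\beta>3/4$, so $Z_{3/4}$ has no body. Its tight subset $Z_{1/2}$ must then equal it. By~\eqref{eq:pi}, the nodes of this set have $\pi\ge1/2$, and all other nodes have $\pi<7/16$. So $Z=Z_{1/2}$, and Lemma~\ref{lem:ports} applies.

We check that $Z$ is a pivot and compute its branches with one call to Lemma~\ref{lem:blocks}. For a single body $y$ we call it on $P-y$ and $\{r\}$, and otherwise on $P$ and $Z$. We then check the sizes of the branches. If either check fails, we draw new samples. The expected number of attempts is at most two.
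\end{proof}

\subsection{The Circuit Graph}

\begin{theorem}[Circuit graph]\label{thm:circuits}
In $O(m\log n+k^3n\log^3(kn))$ expected time we can identify the free arcs and build a digraph $Q$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $Q$ has $O(kn\log n)$ vertices and arcs, and each $f\in I$ is a vertex of $Q$ with no outgoing arc.
\item Each nonfree $e\notin I$ has three \emph{entry vertices} in $Q$. The set of elements of $I$ reachable from at least one of them is exactly $C(e)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Compute the blocks of $I$. By Lemma~\ref{lem:circuit}, this identifies the free arcs. Assign each nonfree arc to the block that it lies inside, and process every block by the following recursion.

\emph{Construction.} We are given a tight set $P$ and some arcs of $E\setminus I$ inside it. Find a pivot $Z$ by Lemma~\ref{lem:pivot}. Every superset of $Z$ is heavy, so we can send $k$ units of flow from outside $P$ to $Z$. Add to $Q$:
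\begin{itemize}
\item a new copy of the residual graph induced by $P$, with all arcs reversed;
\item a new \emph{hub} vertex, with an arc to the copy of each node of $Z$;
\item for each $f\in I[P]$, an arc to the vertex $f$ from the copy of the node that is the head of $f$ \emph{in the residual graph}.
\end{itemize}
If an assigned arc $e=(u,v)$ lies inside the branch containing $v$, pass it to that branch. Otherwise let its entry vertices be the hub and the copies of $u^+$ and $v$. Recurse on all branches.

\emph{Correctness.} Suppose $e=(u,v)$ gets its entry vertices at $P$. Then $X_e\subseteq P$ lies in no branch, so $Z\subseteq X_e$ by~\eqref{eq:branch}. By~\eqref{eq:closed}, a set between $Z$ and $P$ is closed if and only if it is tight. In particular $P$ is closed, and $X_e$ is the smallest closed set containing $Z\cup\{u^+,v\}$. So the copies reachable from the entry vertices are exactly the copies of the nodes of $X_e$. As $X_e$ is closed, an arc $f\in I[P]$ has both ends in $X_e$ if and only if its residual head is in $X_e$. The reachable elements of $I$ thus form $I[X_e]=C(e)$.

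\emph{Running time.} The recursion has $O(\log n)$ levels, and the sets on one level share no bodies. A level therefore adds $O(kn)$ vertices and arcs to $Q$. Its pivots and flows take $O(k^3n\log^2(kn))$ expected time. To pass down the assigned arcs, we mark the nodes of one branch at a time and inspect the arcs whose head is in it. This costs $O(m+kn)$ per level.
\end{proof}

\subsection{Algorithm and Analysis}

The potential below is the one in~\cite[Section~5.3]{Zhou}, applied to our graph $Q$.

\begin{lemma}[Distances and proposals]\label{lem:dijkstra}
Given $Q$ and prices satisfying~\eqref{eq:inv}, the distances $d$ and all proposals can be computed in $O(m+kn\log^2(kn))$ time.
\end{lemma}
\begin{proof}
Delete the vertices of $Q$ that reach no element of $I$, and give the arcs of $Q$ length zero. Add the vertices $V_0+t$ and the following arcs:
\begin{itemize}
\item from $\head(e)$ to each remaining entry vertex of a nonfree $e$, with length $c(e)$ and label $e$;
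\item from each $f\in I$ to $\head(f)$, with length $-c(f)$;
\item from $\head(e)$ to $t$ for each free $e$, with length $c(e)$ and label $e$.
\end{itemize}
By Theorem~\ref{thm:circuits}, a walk between vertices of $V_0+t$ with its interior in $Q$ represents an edge of $\Gamma$ of the same length, and every edge of $\Gamma$ arises in this way.

Put $p(v)=h(v)$ on $V_0$ and $p(t)=0$. For a vertex $x$ of $Q$, let $p(x)$ be the minimum of $-a_h(f)$ over the $f\in I$ reachable from $x$ in $Q$. These values are found in linear time from the strong components of $Q$.

An arc $x\to y$ of length $w$ has reduced length $w+p(y)-p(x)$. On arcs of $Q$ this is nonnegative because $p(x)\le p(y)$. On the three new kinds of arcs it equals, respectively, $a_h(e)-a_h(f)$ for some $f\in C(e)$, zero, and $a_h(e)$. These are nonnegative by Lemma~\ref{lem:matroid}(a).

Give each arc a second length, equal to $1$ if it leaves $V_0$ and $0$ otherwise, and compare lengths lexicographically. Run Dijkstra's algorithm backward from $t$, using Fibonacci heaps~\cite{Fib}. This gives $d$ and a shortest-path tree whose paths project to shortest paths of $\Gamma$ with the fewest edges. One pass over the tree records the label of the first edge of $\Gamma$ on the path from each $v\in V_0$. Proposals of different blocks share only $t$, so reading them off takes $O(n)$ time.
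\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run Algorithm~\ref{alg:phase} until $|I|=k(n-1)$. Report infeasibility if $I$ contains an artificial arc, and return $I$ otherwise.

\emph{Correctness.} This follows from Lemmas~\ref{lem:frank} and~\ref{lem:phase}. Every subroutine gives a correct answer for every outcome of its random choices. Each price is a signed sum of $O(n)$ arc costs, so the algorithm is strongly polynomial.

\emph{Running time.} Line 1 uses Lemma~\ref{lem:blocks}, line 2 uses Theorem~\ref{thm:circuits} and Lemma~\ref{lem:dijkstra}, and line 4 uses Lemma~\ref{lem:extend}. The other lines take $O(kn)$ time. A phase thus takes $O(m\log n+k^3n\log^3(kn))$ expected time. By Lemma~\ref{lem:phase} there are always $O(k\log(kn))$ phases, which gives~\eqref{eq:time}.
\end{proof}

\section{Applications}\label{sec:apps}

In this section $G$ is a simple undirected graph with nonnegative costs, and the instance is assumed feasible. The reductions for (i) and (ii) below are due to Khuller and Raghavachari~\cite{KR}. The reduction for (iii) is due to Auletta et al.~\cite{ADNP}; we sample the root where they try every vertex. Only the running times are new.

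\begin{corollary}\label{cor:apps}
There are algorithms with the following guarantees.
\begin{enumerate}[label=(\roman*)]
\item Ratio $2$ for the cheapest subgraph with $k$ internally disjoint paths from a root to every other vertex, in the expected time~\eqref{eq:time}.
\item Ratio $2+2(k-1)/n$ for the cheapest $k$-vertex-connected spanning subgraph of a complete graph with metric costs, in the expected time~\eqref{eq:time}.
\item For $k\in\{2,3\}$ and general costs, ratio $2$ with high probability for the cheapest $k$-vertex-connected spanning subgraph, in $O(m\log^3n+n\log^5n)$ expected time.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) Turn each edge into two opposite arcs of the same cost, apply Theorem~\ref{thm:main} with $g\equiv1$, and forget the directions. The result is feasible. Both orientations of an undirected optimum form a directed solution, so the cost is at most $2\,\OPT$.

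(ii) Find a cheapest star with $k-1$ edges. Let $S$ be its vertex set and $\sigma$ its cost. Every vertex has degree at least $k$ in an optimum, so $\sigma\le2\,\OPT/n$. By the triangle inequality, the clique on $S$ costs at most $(k-1)\sigma$.

Join a new root to $S$ by edges of cost zero. With these edges, any $k$-vertex-connected spanning subgraph is feasible for (i). Apply (i), remove the root, and add the clique on $S$. After any $k-1$ vertices are deleted, each remaining vertex still has a path to a remaining vertex of the clique. So the result is $k$-vertex-connected, and it costs at most $2\,\OPT+(k-1)\sigma$.

(iii) Pick a root $r$ uniformly at random. Proceed as in (i), but add $1+2c(E)$ to the cost of every arc leaving $r$. Keep the resulting graph $H$ if $r$ has degree $k$ in it.

Such an $H$ is $k$-vertex-connected. Indeed, a separator $S$ with $|S|<k$ would have to contain $r$. For a vertex in a component of $H-S$, at most $k-2$ of its $k$ paths from $r$ meet $S-r$. So $r$ has at least two edges into each component, and its degree is at least $4>k$.

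Let $H^*$ be an edge-minimal optimum. If $r$ has degree $k$ in $H^*$, then the two orientations of $H^*$ give a directed solution with only $k$ arcs leaving $r$. No solution has fewer, so $H$ is kept and $c(H)\le2\,\OPT$.

By Mader's theorem~\cite{Mader}, the vertices of degree above $k$ in a minimally $k$-vertex-connected graph induce a forest. If $H^*$ has $s$ such vertices, at least $(k+1)s-2s$ edges join them to the others. So $(k-1)s\le k(n-s)$, and at least $n/3$ vertices have degree $k$. We make $O(\log n)$ independent trials and return the cheapest graph kept, or $G$ if none was kept.
\end{proof}

\end{document}
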